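\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\zs}{{\mathbb Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}
\title[Sampling self-avoiding walks in quasi-polynomial time]
{Importance sampling of self-avoiding walks\\ in quasi-polynomial time, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Rosenbluth algorithm grows a random self-avoiding walk and attaches to it
an unbiased estimate of $c_n$, the number of $n$-step self-avoiding walks on
$\zs^d$. The relative variance of this estimate is expected to be exponential
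in $n$. Better samplers exist, but in dimensions $2$, $3$ and $4$ their
efficiency rests on conjectures about the growth of $c_n$. On the cubic
lattice, the best unconditional running time has been
$\exp(O(n^{2/5}\log n))$.

We construct, in every dimension, an importance sampler that runs in time
$\exp(O(\log^4 n))$. It returns an unbiased estimate of $c_n$ with small
relative error, together with an almost uniform walk. No conjecture is
assumed. The sampler cuts walks along their Voronoi diagram, and its analysis
needs no upper bound on $c_n$. It also approximates, in quasi-polynomial time,
the connective constant, the number of polygons, and the critical generating
function of walks crossing a cube.
\end{abstract}
\maketitle

%=====================================================================
\section{Introduction}

Fix $d\ge2$. A \emph{self-avoiding walk} (SAW) on $\zs^d$ is a
nearest-neighbour path whose vertices are distinct. Let $\cW_n$ be the set of
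$n$-step SAWs starting from the origin, let $c_n=|\cW_n|$, and let
$\mu=\lim c_n^{1/n}$ be the connective constant. In 1955, Rosenbluth and
Rosenbluth~\cite{RR} proposed to grow a SAW at random, one step after another,
and to record the reciprocal of the probability of the result. This gives an
unbiased estimator of $c_n$. Knuth~\cite{Kn} applied the same idea to walks
crossing a square.

Such estimators deteriorate quickly. Their relative variance is small for
directed walks~\cite{BD}, but Bousquet-M\'elou~\cite{BM} proved that for
partially directed walks crossing a square of side $k$ it is already of order
$2^{k(k+1)}/(k+1)^{2k}$. For the Rosenbluth estimator it is predicted to be
exponential in $n$~\cite{BK}. One is left with a basic question: is there
\emph{any} sampler of SAWs that is provably efficient?

The classical answers are conditional. Suppose that $c_k\le\Psi\mu^k$ for all
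$k\le n$. Building on the Markov chain of Berretti and Sokal~\cite{BS},
Randall and Sinclair~\cite{RS} approximate $c_n$ and sample from $\cW_n$ in a
time that is polynomial in $n$ and $\Psi$. Dimerization
\cite[Chap.~9]{MS}, which concatenates two independent halves until they avoid
each other, takes time $(n\Psi)^{O(\log n)}$. It is conjectured that $\Psi$ is
polynomial in $n$, and Hara and Slade~\cite{HS} proved this for $d\ge5$. In
lower dimensions, the Hammersley--Welsh bound $\log\Psi=O(\sqrt n)$~\cite{HW}
was improved to $O(n^{2/(d+2)}\log n)$ for $d=3,4$ by Kesten~\cite{Ke}, and
very recently to $o(n^{1/3})$ for $d=2$ by Lu~\cite{Lu}. To our knowledge,
these give the best unconditional running times in the literature. Exact
enumeration is slower~\cite{Zb}, and the polynomial sampler of Pegden and
Sevekari~\cite{PS} is restricted to nearly shortest planar paths.

We replace these stretched exponentials by a quasi-polynomial.

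\begin{Theorem}\label{thm:main}
For every $d\ge2$ there are a constant $C$ and a randomized algorithm with the
following properties. Given $n\ge2$ and $\eps\in(0,1)$, the algorithm stops
within time
$$
\exp\big(C\log^4n+C\log n\,\log(1/\eps)\big).
$$
It returns a number $X\ge0$ such that
$$
\E(X)=c_n\qquad\hbox{and}\qquad\E\left|\frac X{c_n}-1\right|\le\eps,
$$
and a walk whose law is within total variation distance $\eps$ of the uniform
law on $\cW_n$.
\end{Theorem}

The algorithm does not need the value of $\mu$. Since
$\mu^n\le c_n\le\mu^ne^{O(\sqrt n)}$, taking $n$ of order $\eps^{-2}$ shows
that $\mu$ can be computed to within $\eps$, with probability at least
$1-\eps$, in time $\exp(O(\log^4(1/\eps)))$.

The obstacle to dimerization is that two independent halves might almost never
avoid each other. We do not rule this out. Instead, we look at the Voronoi
diagram of the vertices of a walk, and say that two times form a \emph{link}
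if their cells touch. The two vertices are then joined by an empty ball, which
can be used in two ways. It closes the portion of the walk between them into a
polygon, so that there are few such portions. It also bypasses this portion,
so that a typical portion cannot be too rare. Linked portions can therefore be
guessed in quasi-polynomially many trials. Now the frontier between the cells
of the past and those of the future is determined by just two linked portions.
Once these are guessed, the past and the future lie in known disjoint regions,
and can be sampled independently.

In Section~\ref{sec:cross} we show that many walks cross a ball. In
Section~\ref{sec:neck} we use empty balls to split polygons, and in
Section~\ref{sec:links} we establish the properties of links. The sampler is
described and analysed in Section~\ref{sec:sampler}. In
Section~\ref{sec:knuth} we apply it to polygons and to the critical version of
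Knuth's problem. We end with some questions that remain open.

\medskip\noindent{\bf Conventions.}
All walks are self-avoiding. The letter $C$ denotes constants that depend only
on $d$. We assume that $n$ is large, since small cases can be treated by
exhaustive search. \emph{Distance} means $\ell^1$-distance unless stated
otherwise, whereas \emph{diameter} refers to the $\ell^\infty$-norm. The
\emph{weight} of a set of walks is $\sum\mu^{-|w|}$, where $|w|$ is the number
of steps. Walks are counted up to translation unless their position is
prescribed.

A \emph{bridge} is a walk whose first coordinate has a strict minimum at the
first vertex and a maximum at the last one. The numbers $b_k$ of $k$-step
bridges satisfy $b_0=1$, $b_{j+k}\ge b_jb_k$, and~\cite[Cor.~3.1.8]{MS}
\begin{equation}\label{eq:kesten}
\sum_kb_k\mu^{-k}=\infty .
\end{equation}
A \emph{loop} of size $m$ is a walk with $m$ vertices whose endpoints are
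adjacent. Let $\mu^m\pi(m,R)$ be the number of loops of size $m$ and diameter
at most $R$. The concatenation of polygons~\cite[Sec.~3.2]{MS} gives
\begin{equation}\label{eq:loops}
\pi(m,\infty)\le Cm .
\end{equation}
These are the only facts about SAWs used in the proof of
Theorem~\ref{thm:main}.

%=====================================================================
\section{Walks crossing a diamond}\label{sec:cross}

\subsection{Framed walks}
A vertex of a walk is \emph{extreme} in the direction
$e\in\{\pm e_1,\dots,\pm e_d\}$ if it maximizes the scalar product with $e$.
It is then extreme in every subwalk that contains it. A walk is \emph{framed}
if both its endpoints are extreme. It is a \emph{corner walk} if they are
extreme in orthogonal directions. Every framed walk is the concatenation of
two corner walks, possibly of length $0$: if the two directions are parallel,
cut at a vertex that is extreme in an orthogonal direction.

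\begin{Lemma}\label{lem:framed}
Let $R\le n^2$, and let $g$ be the weight of the corner walks of length $j$
and diameter at most $R$. Then $\pi(4j+4,2R+1)\ge n^{-C}g^4$. Consequently,
the weight $F$ of all framed walks of diameter at most $n^2$ satisfies
$1\le F\le n^C$.
\end{Lemma}
\begin{proof}
Some set of these corner walks, of weight at least $n^{-C}g$, has common
endpoints $u,v$ and common directions $e,e'$. Let $\rho$ be the reflection
that exchanges $u$ and $u+e$, and $\rho'$ the one that exchanges $v$ and
$v+e'$. The two mirrors are orthogonal. Given four walks of the set, the walks
$w_1$, $\rho'w_2$, $\rho\rho'w_3$ and $\rho w_4$ lie in distinct quadrants.
Reverse the second and the fourth, and join the four walks by three edges.
This gives a loop, from which $w_1,\dots,w_4$ can be recovered. The bound on
$F$ follows from~\eqref{eq:loops}, since $j\le(R+1)^d$.
\end{proof}

For $r\ge1$, let $f(r,\ell)$ be the weight of the framed walks of diameter at
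least $r$ and length at most $\ell$. Bridges are framed, so that
$f(r,\infty)=\infty$ by~\eqref{eq:kesten}. Define
$$
\theta=\frac1{32\,n^2F^3}\qquad\hbox{and}\qquad
L(r)=\min\{\ell: f(r,\ell)\ge\theta\}.
$$
The function $L$ is non-decreasing, with $L(1)=1$ and $L(r)\ge r$.

\begin{Lemma}\label{lem:scale}
Let $1\le r\le n^2$. Among the framed walks with diameter in $[r,2r)$, those of
length at most $L(r)$ have weight at least $n^{-C}$. So do those of length at
least $L(r)$.
\end{Lemma}
\begin{proof}
We first cut a framed walk of diameter $T\ge2r$ into at most five framed
walks, two of which have diameter at least $r$. Cut it at two vertices that
realize the diameter. The three pieces are framed. Along the middle one, a
suitable coordinate $h$ goes from $0$ to $T$ and stays in $[0,T]$. We cut this
piece along a zigzag, in the sense of~\cite{DH}. Let $s_0$ be its first time
with $h=r$. Let $t\ge s_0$ minimize $h$ on the rest of the piece, and let $s$
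maximize $h$ on $[s_0,t]$. Then $s$ maximizes $h$ up to time $t$, and $t$
minimizes $h$ from time $s$ on. Hence cutting at $s$ and $t$ gives three
framed walks. The first and the last have diameter at least $r$, because
$h(s)\ge r\ge h(t)$.

By iteration, every framed walk of diameter at least $r$ is a concatenation,
in some order, of $k\ge1$ framed walks with diameter in $[r,2r)$ and at most
$3k$ framed walks of smaller diameter. Let $a(\ell)$ be the weight of the
framed walks with diameter in $[r,2r)$ and length at most $\ell$. Allowing
pieces of length $0$, we obtain
$$
f(r,\ell)\le\sum_{k\ge1}\binom{4k}ka(\ell)^kF^{3k}
\le\sum_{k\ge1}\big(16F^3a(\ell)\big)^k .
$$
For $\ell=L(r)$ this gives $a(L(r))\ge\theta/(32F^3)$. For $\ell=\infty$ it
gives $a(\infty)\ge1/(16F^3)$, whereas $a(L(r)-1)<\theta\le1/(32F^3)$.
\end{proof}

\subsection{Bricks}
\begin{Lemma}\label{lem:brick}
For $1\le r\le n^2$, there are an integer $s_r\in[2r,4r]$ and a set of bridges
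from $0$ to $s_re_1$, of weight at least $n^{-C}$, which have length at most
$4L(r)$ and whose last $d-1$ coordinates stay in $[-2r,2r]$.
\end{Lemma}
\begin{proof}
Cut each walk of the first set of Lemma~\ref{lem:scale} at two vertices that
realize its diameter. The outer pieces are framed, so the middle pieces have
weight at least $n^{-C}/F^2$. At the cost of another factor $n^{-C}$, we may
assume that the middle pieces have the same displacement, with first
coordinate equal to their diameter $T\in[r,2r)$. Concatenate a step $e_1$, one
such piece, a step $e_1$, and a second such piece with its last $d-1$
coordinates negated. This gives the required bridges, with $s_r=2T+2$.
\end{proof}

We call these bridges, and their images under lattice isometries,
\emph{bricks of scale $r$}. Their diameter is at most $4r$. A single step is a
brick of scale $0$.

\subsection{Crossings}
A \emph{diamond} is the set of vertices at distance at most $\rho$ from its
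\emph{centre}, which is either a vertex or a pair of adjacent vertices. The
integer $\rho\ge0$ is its \emph{radius}. In particular, a single vertex is a
diamond.

\begin{Proposition}\label{prop:cross}
Let $u,v$ be vertices of a diamond $D$, at distance $\ell\le n^2$, and let
$\kappa\ge1$ be an integer. There are an integer $K\le C(\log n+\ell/\kappa)$
and a set of walks from $u$ to $v$ in $D$, of weight at least $n^{-CK}$, such
that:
\begin{itemize}
\item[(a)] each walk is a concatenation of $K$ bricks of scale at most $\kappa$;
\item[(b)] each of these bricks of scale $r\ge1$ is at $\ell^\infty$-distance
more than $4r$ from $u$ and from $v$;
\item[(c)] each walk stays within $\ell^\infty$-distance $2\kappa$ of the
bounding box of $\{u,v\}$.
\end{itemize}
\end{Proposition}
We call these walks \emph{crossings}. Unless stated otherwise we take
$\kappa=n^2$, so that $K\le C\log n$ and the crossings have weight at least
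$e^{-C\log^2n}$.
\begin{proof}
Choose a shortest path $g(0),\dots,g(\ell)$ from $u$ to $v$ as follows. First
take the steps that decrease the distance to the centre, one coordinate after
another. Then take the step that preserves this distance, if there is one.
Finally take the steps that increase it, again one coordinate after another.
The path consists of at most $2d+1$ straight segments. Let $\Delta(t)$ be the
distance from $g(t)$ to the nearer end of its segment. By construction, all
vertices within distance $\Delta(t)$ of $g(t)$ lie in $D$.

Cut each segment into intervals, greedily: from position $t$, advance by $s_r$,
where
$$
r=\min\Big(\kappa,\Big\lfloor\frac{\Delta(t)}{7d+4}\Big\rfloor\Big)
$$
and $s_0=1$. Then $\Delta\ge7dr$ on the whole interval. Each move advances by
at least $1$, and by at least $\min(\kappa,\Delta(t)/(7d+4))$. Hence there are
$K\le C(\log n+\ell/\kappa)$ intervals. Replace each of them by an arbitrary
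brick of its scale $r$ with the same endpoints.

A vertex of a brick that projects onto $g(t)$ is within distance
$2dr\le\frac27\Delta(t)$ of $g(t)$. Thus it lies in $D$. It is at distance at
least $5dr$ from $u$ and $v$, which gives (b), and (c) is clear. Bricks on the
same segment occupy disjoint slabs. If $t<t'$ belong to different segments,
then $g(t)$ and $g(t')$ are at distance $t'-t\ge\Delta(t)+\Delta(t')$, so that
vertices projecting onto them are distinct. The concatenation is therefore
self-avoiding. It determines the bricks, and Lemma~\ref{lem:brick} gives the
bound on the weight.
\end{proof}

%=====================================================================
\section{Necklaces}\label{sec:neck}

\subsection{Empty diamonds}
Two sets are \emph{adjacent} if they contain adjacent vertices. A diamond
\emph{joins} two sets if it is adjacent to both. In this role we also allow a
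\emph{void} diamond, with no vertex, which joins two sets when they are
adjacent to each other.

\begin{Lemma}\label{lem:empty}
Let $S\subset\zs^d$, let $p,p'$ be adjacent vertices, and let $y,y'$ be points
of $S$ nearest to $p$ and to $p'$. Then $y$ and $y'$ are joined by a diamond
that avoids $S$. Unless it is void, its centre is contained in $\{p,p'\}$ and
its radius is at most the distance from $p$ to $S$.
\end{Lemma}
\begin{proof}
By symmetry, assume that the distances from $p$ and $p'$ to $S$ are
$\rho\le\rho'$. If $\rho'=0$, take the void diamond. If $\rho'=\rho+1$, take
centre $p'$ and radius $\rho$. If $\rho'=\rho\ge1$, take centre $\{p,p'\}$ and
radius $\rho-1$.
\end{proof}

The next lemma provides a balanced chord. Its proof is a winding argument, as
for Sperner's lemma.

\begin{Lemma}\label{lem:split}
Let $Y_1,\dots,Y_s$ be disjoint diamonds with centres in a box $\Gamma$ of
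diameter $R$, such that cyclically consecutive ones are adjacent. Suppose that
$m\ge5$ of them are marked. Then there are indices $i<j$ such that:
\begin{itemize}
\item between $m/4$ and $3m/4$ of the diamonds $Y_i,\dots,Y_{j-1}$ are marked;
\item $Y_i$ and $Y_j$ are joined by a diamond that avoids $Y_1,\dots,Y_s$, and
that either is void, or has its centre in $\Gamma$ and radius at most $dR$.
\end{itemize}
\end{Lemma}
\begin{proof}
For $p\in\Gamma$, choose a diamond $Y_i$ nearest to $p$, and let
$g(p)\in\zs/m\zs$ be the number of marked diamonds among $Y_1,\dots,Y_{i-1}$.
Suppose that the conclusion fails. By Lemma~\ref{lem:empty}, for adjacent
$p,p'\in\Gamma$, the difference $g(p')-g(p)$ then has a representative in
$(-m/4,m/4)$. Call it the increment of the edge $(p,p')$. The sum of the
increments around a unit square is a multiple of $m$ of modulus less than $m$,
so it vanishes. Since $\Gamma$ is a box, the sum vanishes along every closed
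path in $\Gamma$.

The nearest-point projection onto $\Gamma$ maps each $Y_i$ into itself and does
not increase distances. Hence the connected sets $Y_i\cap\Gamma$ are still
cyclically adjacent, and some closed path in $\Gamma$ runs through them in
order. Its increment is $1$ when it leaves a marked diamond, and $0$
otherwise. The sum is $m$, a contradiction.
\end{proof}

\subsection{Enumeration of necklaces}
Let $\Omega=[-n,n]^d\cap\zs^d$. A diamond is \emph{admissible} if it is void,
or has its centre in $\Omega$ and radius at most $2dn$. There are at most $n^C$
admissible diamonds.

A \emph{necklace} is a cyclic sequence whose terms are admissible diamonds and
at least two distinct \emph{times} in $[0,n]$. Void diamonds are omitted. A
\emph{realization} of the necklace replaces each time by a vertex of $\Omega$,
so that all terms become pairwise disjoint sets and consecutive terms are
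adjacent.

\begin{Lemma}\label{lem:count}
There is a number $Q=e^{C\log^2n}$ such that every necklace with $m$ times and
$q$ diamonds has at most $\mu^mQ^{q+1}$ realizations.
\end{Lemma}
\begin{proof}
Given a realization, choose an entrance and an exit in each diamond, so that
the exit of every term is adjacent to the entrance of the next one. These
choices divide the realizations into at most $n^{Cq}$ classes. Within a class,
replace each diamond by an arbitrary crossing from its entrance to its exit.
We obtain a loop, which determines the realization and the crossings. It lies
in a fixed box of side $Cn$, and by~\eqref{eq:loops} the loops in this box have
weight at most $n^C$. Hence the size of the class is at most
$n^C\mu^{m+q}e^{Cq\log^2n}$.
\end{proof}

\subsection{Bridges of every length}
To compare walks of different lengths, we need the following bound. We obtain
it by splitting loops, much as lattice trees are split in~\cite{JvR}.

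\begin{Proposition}\label{prop:bridge}
For $0\le k\le n$, we have $b_k\ge\mu^ke^{-C\log^3n}$.
\end{Proposition}
\begin{proof}
Let $A=\lceil C_1\log n\rceil$, where $C_1$ is a large constant. We claim that
for $A\le k\le n$ there is an $m\le k$ such that
\begin{equation}\label{eq:alt}
\hbox{either}\quad m>k/A\ \hbox{ and }\ \pi(m,\infty)\ge n^{-C},\qquad
\hbox{or}\quad m>k/4\ \hbox{ and }\ \pi(m,\infty)\ge e^{-C\log^2n}.
\end{equation}

\noindent{\bf Step 1. Loops that are long enough.}
Let $r$ be the least integer with $L(r)>k/A$. Then $2\le r\le n$. Each walk of
the second set of Lemma~\ref{lem:scale} consists of two corner walks, one of
which has length at least $L(r)/2$. Hence, for some $j\ge L(r)/2$, the corner
walks of length $j$ and diameter less than $2r$ have weight at least $n^{-C}$.
By Lemma~\ref{lem:framed}, $\pi(m,4r)\ge n^{-C}$ for some $m$ with
$k/A<m\le n^C$. If $m\le k$, the first alternative in~\eqref{eq:alt} holds.

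\medskip\noindent{\bf Step 2. Shortening them.}
Suppose that $m>k$, and let $\kappa=\lceil(r-1)/\log n\rceil$. As
$\kappa\le r-1$, bricks of scale at most $\kappa$ have length at most $4k/A$.
Consider a loop of size $m$ and diameter at most $R$, where
$R\le C\kappa\log n$. Apply Lemma~\ref{lem:split} to its vertices, all marked.
This cuts the loop into two arcs, with $m$ edges in total, whose common ends
are joined by a diamond that avoids the loop. Each arc can be closed into a
loop by any crossing of this diamond with parameter $\kappa$, or directly if
the diamond is void. Such a crossing has at most $C\log n$ bricks. If $C_1$ is
large enough, the new loops thus have sizes in $[m/4,9m/10]$. Their diameters
are at most $R+6\kappa$.

The indices and positions of the cuts, the diamond, and the ends of the
crossing take at most $n^C$ values. Once they are fixed, the number of loops is
at most the product of the numbers of possible first and second arcs. Closing
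these arcs in all possible ways, we obtain
$$
\pi(m,R)\le Q_1\max_{m/4\le m'\le9m/10}\pi(m',R+6\kappa)^2,
\qquad Q_1=e^{C\log^2n}.
$$
So if $\pi(m,R)\ge1/Q_1$, then $\pi(m',R+6\kappa)\ge1/Q_1$ for one of these
$m'$. Start from $R=4r$ and iterate until the size falls in $(k/4,k]$. This
takes at most $C\log n$ rounds, with $C$ independent of $C_1$, so that indeed
$R\le C\kappa\log n$ throughout. This proves~\eqref{eq:alt}.

\medskip\noindent{\bf Step 3. From loops to bridges.}
A loop consists of two arcs going from a vertex of minimal first coordinate to
a vertex of maximal first coordinate. Put a step $e_1$ before each arc and
concatenate them. This gives $b_{m+2}\ge\mu^m\pi(m,\infty)/(Cm^2)$.

As long as $k\ge A+2$, apply~\eqref{eq:alt} to $k-2$, use
$b_k\ge b_{m+2}b_{k-m-2}$, and replace $k$ by $k-m-2$. The first alternative
occurs at most $A\log n$ times, and the second at most $C\log n$ times. For the
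final $k<A+2$, use $b_k\ge1$. The total loss is $e^{-C\log^3n}$.
\end{proof}

%=====================================================================
\section{The Voronoi diagram of a walk}\label{sec:links}

\subsection{Links}
Let $w=(w_s)_{s\in J}$ be a walk in $\Omega$, indexed by an interval $J$. For a
non-empty $V\subset J$ and $p\in\Omega$, let $\lambda_V(p)$ be the time
$s\in V$ for which $w_s$ is nearest to $p$. In case of a tie, take the
smallest time. A pair $(i,j)$ with $i<j$ is a \emph{link} of $w$ if
$\lambda_J(p)=i$ and $\lambda_J(p')=j$ for some adjacent $p,p'\in\Omega$.
Consecutive times always form a link. By Lemma~\ref{lem:empty}, if $(i,j)$ is a
link, then $w_i$ and $w_j$ are joined by an admissible diamond that avoids $w$.
A link $(i,j)$ \emph{straddles} $t$ if $i\le t<j$.

The following lemma is a lattice version of Voronoi condensing for the
nearest-neighbour rule in classification~\cite{TBP}.

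\begin{Lemma}\label{lem:wall}
Let $t,t+1\in J$, and let $V\subset J$ be an interval that contains all links
straddling $t$. Then, for all $p\in\Omega$,
$$
\lambda_V(p)\le t\iff\lambda_J(p)\le t.
$$
Moreover, $w$ and its restriction to $V$ have the same links straddling $t$.
\end{Lemma}
\begin{proof}
Note that $\lambda_V(p)=\lambda_J(p)$ whenever $\lambda_J(p)\in V$. Call
$(-\infty,t]$ and $(t,\infty)$ the two sides. Let $s=\lambda_V(p)$, and follow
a shortest path from $p$ to $w_s$. It stays in $\Omega$, and $\lambda_V$ equals
$s$ along it, by the triangle inequality and the rule for ties. At its end,
$\lambda_J=s$. Suppose that $\lambda_J(p)$ is not on the side of $s$. Then
$\lambda_J$ changes side between two consecutive vertices of the path. Its two
values there form a link straddling $t$, so they lie in $V$. Hence both equal
$s$, a contradiction.

The links straddling $t$ thus come from the same edges $(p,p')$ for both walks,
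and $\lambda_V=\lambda_J$ at the ends of these edges.
\end{proof}

\subsection{Bypassing a link}
\begin{Proposition}\label{prop:gap}
Let $0\le i<j\le n$. The walks of $\cW_n$ for which $(i,j)$ is a link have at
most
$$
c_n\,\mu^{-(j-i)}e^{C\log^3n}
$$
distinct restrictions to $[0,i]\cup[j,n]$.
\end{Proposition}
\begin{proof}
We replace the missing portion by a crossing. The difficulty is that the
resulting walk may be longer than $n$, and we have no useful upper bound on the
number of longer walks. We therefore peel off pieces until the excess is gone.

\medskip\noindent{\bf Step 1. The bypass.}
At the cost of a factor $n^C$, fix the diamond that joins $w_i$ and $w_j$ and
avoids $w$, and fix neighbours $u$ of $w_i$ and $v$ of $w_j$ in it. Connect
$w_i$ to $w_j$ by a step, an arbitrary crossing from $u$ to $v$, and another
step. If the diamond is void, use a single step. The resulting walk $w'$
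determines the restriction and the crossing. By Proposition~\ref{prop:cross},
it suffices to show that the walks $w'$ have weight at most
$c_n\mu^{-n}e^{C\log^3n}$.

Call the inserted steps \emph{new} and the others \emph{old}. There are at most
$n-1$ old steps, and the new steps form $K\le C\log n$ bricks. The diameter of
$w'$ is at most $n^2$.

\medskip\noindent{\bf Step 2. Peeling.}
Cut $w'$ at an extreme vertex, into a prefix $\alpha_0$ and a suffix $\beta_0$.
We shorten $\alpha_0$ by a variant of the Hammersley--Welsh
decomposition~\cite{HW}. The current prefix $\alpha$ ends at an extreme vertex.
Choose two vertices that realize its diameter, and remove the part of $\alpha$
that follows the earlier one. The removed \emph{piece} is framed and has the
same diameter as $\alpha$. What remains again ends at an extreme vertex. Stop
as soon as $|\alpha|$ is at most the number of old steps of $\alpha_0$.

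Call a framed walk of diameter $r\ge1$ \emph{short} if its length is less than
$L(r)$. We claim that at most $6K$ of the removed pieces are not short.

No piece is contained in one of the $K$ bricks of scale $r\ge1$. Indeed, the
current prefix would then contain both $u$ and a vertex of that brick. Its
diameter would exceed $4r$ by Proposition~\ref{prop:cross}(b), while that of
the piece is at most $4r$. So a piece that contains a new step contains the
first or the last step of a brick. There are at most $2K$ such pieces.

Now suppose that we have removed $4K$ pieces that are not short and have only
old steps, leaving a prefix $\alpha$ of diameter $R\ge1$. These pieces have
diameter at least $R$, so we have removed at least $4KL(R)$ old steps. By
Proposition~\ref{prop:cross}(b) again, every brick that meets $\alpha$ has
scale less than $R$. Thus $\alpha$ has at most $4KL(R)$ new steps, and the
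peeling stops. This proves the claim.

\medskip\noindent{\bf Step 3. Counting.}
Peel $\beta_0$ symmetrically. Then $w'$ consists of a walk $\alpha$ ending at
an extreme vertex, a sequence of framed pieces of which at most $12K$ are not
short, and a walk $\beta$ starting from an extreme vertex. Moreover,
$|\alpha|+|\beta|\le n-1$. The short walks of diameter at most $n^2$ have
weight at most $n^2\theta\le1/2$. Hence the sequences of pieces have weight at
most
$$
\sum_{k\le12K}2^{k+1}F^k\le e^{C\log^2n}.
$$
Let $h_a$ be the number of $a$-step walks ending at an extreme vertex. Apply
isometries so that $\alpha$ ends at a maximum of the first coordinate and
$\beta$ starts from a minimum. They can then be connected by any bridge
followed by a step $e_1$. Therefore
$h_ah_{a'}b_{n-1-a-a'}\le(2d)^2c_n$, and Proposition~\ref{prop:bridge} gives
$$
\sum_{a+a'\le n-1}h_ah_{a'}\mu^{-a-a'}\le c_n\mu^{-n}e^{C\log^3n}.
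$$
Multiplying the last two displays completes the proof.
\end{proof}

%=====================================================================
\section{The sampler}\label{sec:sampler}

\subsection{Nested importance sampling}\label{sec:nested}
We use a recursive scheme of the kind studied in~\cite{Li,NLS}. A \emph{task}
$T$ asks for vertices of $\Omega$ to be assigned to certain \emph{free} times.
Its set of solutions is denoted by $\cC_T$. The sampler returns a number
$X\ge0$ and, if $X>0$, a solution.

Some tasks are \emph{small}. For these, the sampler lists $\cC_T$, and returns
$X=|\cC_T|$ with a uniform solution. Every other task comes with
$\Lambda_T\ge1$ \emph{plans}. A plan divides the free times among at most four
subtasks, to be solved in order. Each subtask may depend on the solutions of
the previous ones. Every $\sigma\in\cC_T$ has a designated \emph{canonical
plan}, under which its restrictions $\sigma_1,\sigma_2,\dots$ solve the
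successive subtasks $T_1,T_2,\dots$

A \emph{trial} picks a plan uniformly and calls the sampler on its subtasks,
obtaining numbers $X_1,X_2,\dots$ Its score is $Y=\Lambda_T\prod_kX_k$ if the
returned solutions together form a solution of $T$ whose canonical plan is the
one that was picked. Otherwise its score is $0$. The sampler performs $M$
independent trials, where $M$ is a parameter. It returns their mean score $X$,
and the solution of one trial, chosen with probability proportional to its
score.

Let $\one_\sigma$ be the indicator of the event that $\sigma$ is returned, and
set $S_T(\sigma)=\E(X^2\one_\sigma)$.

\begin{Lemma}\label{lem:moment}
For $\sigma\in\cC_T$ we have $\E(X\one_\sigma)=1$. In particular,
$\E(X)=|\cC_T|$. If $T$ is small, then $S_T(\sigma)=|\cC_T|$. Otherwise,
$$
S_T(\sigma)\le|\cC_T|+\frac{\Lambda_T}M\prod_kS_{T_k}(\sigma_k),
$$
where the subtasks are those of the canonical plan of $\sigma$.
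\end{Lemma}
\begin{proof}
The case of small tasks is clear. Otherwise, let $Y$ be the score of the first
trial, and let $\chi$ indicate that this trial produces $\sigma$. Conditioning
on the successive calls gives, by induction, $\E(Y\chi)=1$ and
$\E(Y^2\chi)=\Lambda_T\prod_kS_{T_k}(\sigma_k)$. In particular,
$\E(Y)=|\cC_T|$. The first trial is chosen with probability $Y/(MX)$. By
symmetry, $\E(X\one_\sigma)=\E(Y\chi)$, and
$$
\E(X^2\one_\sigma)=\E(XY\chi)=\frac{M-1}M\,|\cC_T|+\frac1M\,\E(Y^2\chi).
\qedhere
$$
\end{proof}

\subsection{Two kinds of tasks}\label{sec:tasks}
A \emph{necklace task} consists of a necklace $\cN$ and an assignment $\phi$ of
vertices to some of its times. The other times are free. The solutions are the
ways of completing $\phi$ into a realization. The task is small if $\cN$ has
$m\le4$ times, counting both the assigned and the free ones.

Otherwise, write $\cN=(Y_1,\dots,Y_s)$. A plan consists of:
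\begin{itemize}
\item indices $i<j$ such that between $m/4$ and $3m/4$ of the terms
$Y_i,\dots,Y_{j-1}$ are times;
\item an admissible diamond $D$;
\item diamonds $\bar Y_i$ and $\bar Y_j$, where $\bar Y=Y$ if $Y$ is a diamond,
and $\bar Y$ is a vertex of $\Omega$ if $Y$ is a time.
\end{itemize}
The two subtasks have necklaces
$$
\cN_1=(Y_i,\dots,Y_{j-1},\bar Y_j,D)\qquad\hbox{and}\qquad
\cN_2=(Y_j,\dots,Y_s,Y_1,\dots,Y_{i-1},\bar Y_i,D),
$$
with the restrictions $\phi_1,\phi_2$ of $\phi$. The canonical plan of a
solution is the first plan, in a fixed order, for which its restrictions solve
both subtasks. Such a plan exists by Lemma~\ref{lem:split}, applied with the
times marked.

\medskip
A \emph{walk task} consists of intervals $I\subset J\subset[0,n]$, an
assignment $\phi$ on $J\setminus I$, and a region $U\subset\Omega$. The free
times are those of $I$. The solutions are the ways of completing $\phi$ into a
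walk indexed by $J$ and contained in $U$. The task is small if $|I|\le1$.

Otherwise, let $t=\lfloor(\min I+\max I)/2\rfloor$. A plan consists of times
$i\le i'\le t<j\le j'$ in $J$ and two admissible diamonds $D,D'$. There are
four subtasks, each of which keeps the vertices already assigned to its times.
\begin{enumerate}
\item The necklace task $(i,i+1,\dots,j,D)$, with free times $A_1=I\cap[i,j]$.
\item The necklace task $(i',i'+1,\dots,j',D')$, with free times
$A_2=I\cap(j,j']$.
\item The walk task on $J\cap[0,t]$, with free times $I^-=I\cap[0,i)$ and
region $\{p\in U:\lambda_{[i,j']}(p)\le t\}$.
\item The walk task on $J\cap(t,n]$, with free times $I^+=I\cap(j',n]$ and
region $\{p\in U:\lambda_{[i,j']}(p)>t\}$.
\end{enumerate}
The two regions are known after the first two subtasks, since all times of
$[i,j']$ have then been assigned.

For the canonical plan of a solution, consider the links that straddle $t$ in
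the corresponding walk indexed by $J$. Let $(i,j)$ be one with $i$ minimal, and
$(i',j')$ one with $j'$ maximal. Let $D$ and $D'$ be admissible diamonds that
join their ends and avoid the walk. All ties are broken in a fixed order. The
restrictions of the solution then solve the first two subtasks, and they solve
the last two by Lemma~\ref{lem:wall}.

\medskip
The algorithm calls the sampler on the walk task with $J=[0,n]$, $I=[1,n]$,
$\phi(0)=0$ and $U=\Omega$, whose set of solutions is $\cW_n$. If $X=0$, it
returns a straight walk.

The number $|I|$, or the number $m$ of times, decreases geometrically along the
recursion. The depth is thus at most $C\log n$, and all necklaces have $O(n)$
terms. Consequently every task has at most $\Lambda=n^C$ plans. Testing a
solution, finding its canonical plan and solving a small task all take
polynomial time. The scores are rational numbers with $n^C\log M$ digits. The
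running time is therefore at most
\begin{equation}\label{eq:time}
(4M)^{C\log n}.
\end{equation}

\subsection{The second moment}
For a necklace task, let $B(\cN,\phi)$ be the largest value of $S_T(\sigma)$,
or $0$ if there is no solution.

\begin{Proposition}\label{prop:neck}
Assume that $M\ge4\Lambda^2Q^5$. Let $\cN$ have $m$ times and $q$ diamonds, and
let $\phi$ range over all assignments on a fixed subset of its times. Then
$$
\sum_\phi B(\cN,\phi)\le2\mu^mQ^{q+1}.
$$
\end{Proposition}
\begin{proof}
For $m\le4$ this follows from Lemma~\ref{lem:count}. Otherwise,
Lemma~\ref{lem:moment} gives
$$
B(\cN,\phi)\le|\cC_T|+\frac\Lambda M\sum_{\rm plans}
B(\cN_1,\phi_1)B(\cN_2,\phi_2).
$$
The plans do not depend on $\phi$, and $\phi_1$ and $\phi_2$ vary
independently. The necklaces $\cN_1$ and $\cN_2$ have $m$ times and at most
$q+4$ diamonds in total. By Lemma~\ref{lem:count} and induction, the sum over
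$\phi$ is at most $\mu^mQ^{q+1}+4\Lambda^2\mu^mQ^{q+6}/M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
$$
\delta=\eps^2/9,\qquad H=\delta^{-1}e^{C_2\log^3n},\qquad
M=\lceil4\Lambda H^5/\delta\rceil,
$$
where $C_2$ is a large constant. Then Proposition~\ref{prop:neck} applies,
and~\eqref{eq:time} gives the announced running time. We have $\E(X)=c_n$ by
Lemma~\ref{lem:moment}. The rest of the proof has four steps.

\medskip\noindent{\bf Step 1. Good walks.}
For $w\in\cW_n$ and $A\subset[1,n]$, let $N(A)$ be the number of walks of
$\cW_n$ that agree with $w$ outside $A$. Say that $w$ is \emph{good} if the
following two conditions hold. The intervals in them may be empty.
\begin{itemize}
\item[(G1)] For all disjoint intervals $A,A'\subset[1,n]$, we have
$N(A)N(A')\le HN(A\cup A')$.
\item[(G2)] For every link $(i,j)$ of $w$, every admissible diamond $D$ and
every interval $A\subset[i,j]\setminus\{0\}$, we have $B(\cN,\phi)\le HN(A)$.
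Here $\cN=(i,\dots,j,D)$, and $\phi$ is the restriction of $w$ to
$[i,j]\setminus A$.
\end{itemize}
We show that a uniform walk $w$ is good with probability at least $1-\delta$.

For (G1), condition on $w$ outside $A\cup A'$. The remaining $N=N(A\cup A')$
walks are the edges of a bipartite graph, whose vertices are their restrictions
to $A$ and to $A'$. The conditional mean of $N(A)N(A')/N$ is
$$
\frac1{N^2}\sum_{{\rm edges}\ xy}\deg(x)\deg(y)\le1 .
$$

For (G2), fix $i,j,D,A$, and group the walks by their restriction outside $A$.
Each group has $N(A)$ elements. A group is determined by $\phi$ together with
the restriction to $[0,i]\cup[j,n]$ of any one of its elements. By
Propositions~\ref{prop:gap} and~\ref{prop:neck},
$$
\E\left(\one_{(i,j)\text{ is a link}}\,\frac{B(\cN,\phi)}{N(A)}\right)
\le\mu^{-(j-i)}e^{C\log^3n}\cdot2\mu^{j-i+1}Q^2\le e^{C\log^3n}.
$$
There are at most $n^C$ conditions in all. Markov's inequality gives the claim
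when $C_2$ is large enough.

\medskip\noindent{\bf Step 2. The tasks of a walk.}
Fix $w\in\cW_n$ and write $\lambda=\lambda_{[0,n]}$. Start from the initial
task and follow the canonical plans of $w$ and of its restrictions. We claim
that every walk task $T=(I,J,\phi,U)$ met in this way has two properties:
\begin{itemize}
\item[(a)] $U=\lambda^{-1}(J)$;
\item[(b)] if $(a,b)$ is a link of $w$ and $[a,b]$ meets $I$, then
$[a,b]\subset J$.
\end{itemize}
This is clear for the initial task. Suppose that it holds for a task that is
not small. Since $t\in I$, all links of $w$ that straddle $t$ lie in $J$. By
Lemma~\ref{lem:wall}, they are exactly the links straddling $t$ in the
restriction of $w$ to $J$. Hence the pairs $(i,j)$ and $(i',j')$ of the
canonical plan are links of $w$ itself, and $[i,j']$ contains every link of $w$
that straddles $t$. A second application of Lemma~\ref{lem:wall} gives (a) for
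the two walk subtasks. A link that meets $I^-$ lies in $J$ and starts before
$i$. It cannot straddle $t$, so it lies in $J\cap[0,t]$. The case of $I^+$ is
symmetric, and (b) follows.

By (a), the vertices $w_s$ with $s\notin J$ lie outside $U$. By (b), applied to
consecutive times, the neighbours of $I$ in $[0,n]$ belong to $J$. So any
solution of $T$, substituted into $w$, yields a walk of $\cW_n$. That is,
\begin{equation}\label{eq:subst}
|\cC_T|\le N(I).
\end{equation}

\medskip\noindent{\bf Step 3. The second moment at a good walk.}
Now let $w$ be good. We show that every walk task of Step 2 satisfies
\begin{equation}\label{eq:second}
S_T(w|_I)\le(1+\delta)N(I).
\end{equation}
For small tasks, this follows from~\eqref{eq:subst}. For the others, apply
Lemma~\ref{lem:moment}. Bound the two necklace subtasks by (G2), and the two
walk subtasks by induction:
$$
S_T(w|_I)\le N(I)+\frac{4\Lambda H^2}M\,N(I^-)N(A_1)N(A_2)N(I^+).
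$$
The sets $I^-,A_1,A_2,I^+$ are consecutive intervals that partition $I$. Three
applications of (G1) bound the product of the four factors by $H^3N(I)$.
This gives~\eqref{eq:second}, by the choice of $M$.

\medskip\noindent{\bf Step 4. Conclusion.}
For the initial task, we have $\E(X\one_w)=1$ for every $w$, and
$\E(X^2\one_w)\le(1+\delta)c_n$ for every good $w$. By the Cauchy--Schwarz
inequality, each good walk is returned with probability at least
$1/((1+\delta)c_n)$. The total variation distance to the uniform law is thus at
most $2\delta$.

Let $X'=X$ if the returned walk is good, and $X'=0$ otherwise. Let
$g\ge1-\delta$ be the proportion of good walks. Then $\E(X-X')\le\delta c_n$,
and
$$
\E\big((X'/c_n-1)^2\big)\le(1+\delta)g-2g+1\le2\delta .
$$
Hence $\E|X/c_n-1|\le\delta+\sqrt{2\delta}\le\eps$.
\end{proof}

%=====================================================================
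\section{Polygons, and walks crossing a cube}\label{sec:knuth}

For walks that can be closed by boundedly many diamonds, necklace tasks
suffice, and we can bound the variance itself. Let $p_n$ be the number of
$n$-step polygons up to translation. Let $Z_k(x)=\sum_wx^{|w|}$, where $w$ runs
over the walks in $[0,k]^d$ that go from $(0,\dots,0)$ to $(k,\dots,k)$. Knuth
estimated $Z_k(1)$ for $d=2$. The critical value of $x$ is $1/\mu$.

\begin{Proposition}\label{prop:knuth}
Let $\eps\in(0,1)$. For even $n\ge4$, there is an unbiased estimator of $p_n$
with relative variance at most $\eps$, computable in time
$e^{C\log^3n}/\eps$. For $k\ge2$, there is an unbiased estimator of the
polynomial $Z_k(x)$, computable in time $e^{C\log^3k}/\eps$, whose relative
variance at $x=1/\mu$ is at most $\eps$.
\end{Proposition}
\begin{proof}
Take $M=\lceil4\Lambda^2Q^5\rceil$, so that one call takes time
$e^{C\log^3n}$. Since we can average independent runs, it suffices to bound the
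relative variance of one run by $e^{C\log^3n}$.

For polygons, use the necklace $(0,1,\dots,n-1)$ with $\phi(0)=0$. It has
$2np_n$ solutions, and Proposition~\ref{prop:neck} gives
$\E(X^2)\le2np_n\cdot2\mu^nQ$. It is known that
$p_{2j+2}\ge b_j^2/(Cj^{d+3})$ for $j\ge1$~\cite[Thm.~3.2.4]{MS}. Thus
$p_n\ge\mu^ne^{-C\log^3n}$ by Proposition~\ref{prop:bridge}, and the first
statement follows.

For the cube, let $k$ be large and $n=(k+1)^d$. With a run of $2\rho+1$
consecutive vertices of a path, associate the diamond of radius $\rho$ around
its middle vertex. Disjoint runs on a shortest path give disjoint diamonds.

Consider the following path from $(k,\dots,k)$ to the origin. Raise $x_1$ to
$2k$, lower $x_2$ to $-k$, lower $x_3,\dots,x_d$ and then $x_1$ to $0$, and
finally raise $x_2$ to $0$. Two consecutive segments form a shortest path, and
non-consecutive segments are at distance at least $k$. Cut the inner vertices
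of the path into $q\le C$ straight runs of odd size at most $k/2$. The
associated diamonds $D_1,\dots,D_q$ are disjoint and avoid the cube. Hence
every $\ell$-step walk crossing the cube solves the necklace task
$(0,\dots,\ell,D_1,\dots,D_q)$, with the times $0$ and $\ell$ assigned to the
two corners. Let $X_\ell$ be the number returned for this task, replaced by $0$
if the returned walk leaves the cube. Use independent calls for
$1\le\ell<n$. Then $\sum_\ell X_\ell x^\ell$ has mean $Z_k(x)$. By
Proposition~\ref{prop:neck}, its variance at $1/\mu$ is at most
$2\mu Q^{q+1}Z_k(1/\mu)$.

It remains to bound $Z_k(1/\mu)$ from below. Take the shortest path between the
two corners that uses the directions $e_1,\dots,e_d$ cyclically. Cut it into
$O(\log k)$ runs of odd size, growing geometrically away from each corner,
whose diamonds lie in the cube. Crossing each diamond by
Proposition~\ref{prop:cross} gives $Z_k(1/\mu)\ge e^{-C\log^3k}$.
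\end{proof}

%=====================================================================
\section{Final comments}

\subsection{Polynomial time}
Our sampler is not meant for practical use, and we have not reached polynomial
time. Two logarithms in the exponent come from Proposition~\ref{prop:cross},
where a power of $n$ is lost at every scale. A third comes from
Proposition~\ref{prop:bridge}, and the last from the depth of the recursion.
For unconfined walks, we control the second moment only outside an exceptional
set of walks. This is why Theorem~\ref{thm:main} bounds the mean error rather
than the variance.

\subsection{The growth of $c_n$}
The proof gives no new upper bound on $c_n/\mu^n$. It shows that one can sample
and count SAWs without first settling this question, which is where the earlier
analyses stopped.

\subsection{Knuth's numbers}
The value $x=1$ is supercritical, and Proposition~\ref{prop:knuth} does not
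cover it. At that fugacity, the loops in a box have exponentially large total
weight, so that the argument behind Lemma~\ref{lem:count} no longer gives a
useful bound. Can $Z_k(1)$ be approximated in time quasi-polynomial in $k$?

\end{document}
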